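\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\setlist[enumerate]{label=\rm{(\arabic*)}, ref=(\arabic*)}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cP}{\mathcal{P}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}

\newtheorem*{MainThm}{Theorem \ref{thm:Main}}
\newtheorem*{corFree}{Corollary \ref{cor:FreeSolvable}}
\newtheorem*{corSections}{Corollary \ref{cor:Sections}}

\theoremstyle{definition}
\newtheorem{qu}[thm]{Question}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}

\title[Free solvable groups in finitely presented solvable groups]{Free solvable groups embed in finitely presented solvable groups}
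\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Baumslag and Remeslennikov proved that every finitely generated metabelian group embeds in a finitely presented metabelian group. We give a sufficient condition for a group to embed in a finitely presented solvable group, and we show that it passes from a group $H$ to the wreath product $\Z^r\wr H$. The proof rests on presenting large direct powers by means of their diagonals and twisted diagonals. It follows that every finitely generated free solvable group of derived length $n$ embeds in a finitely presented solvable group of derived length at most $3n-2$. The case $n=3$ answers a question of Baumslag and Remeslennikov.
\end{abstract}

\maketitle

\section{Introduction}

In 1973, Baumslag \cite{Baumslag73} and Remeslennikov \cite{Remeslennikov73} discovered that Higman's embedding theorem \cite{Higman61} has a metabelian counterpart: every finitely generated metabelian group is a subgroup of a finitely presented metabelian group (see \cite{BaumslagMikhailovOrr12} for an exposition). Here and below, finite presentations are taken in the class of all groups, and not relative to a variety. Thomson \cite{Thomson77} then showed that every finitely generated solvable linear group embeds in a finitely presented solvable linear group.

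Both theorems concern groups that are virtually nilpotent-by-abelian. Finitely presented solvable groups can already be algorithmically very complicated within that class \cite{KharlampovichMyasnikovSapir17}, and Robinson and Strebel \cite{RobinsonStrebel82} found some outside of it. On the other hand, the work of Bieri and Strebel \cite{BieriStrebel80} puts severe restrictions on their structure. The first test case for a more general embedding theorem is the following question of Baumslag and Remeslennikov, recorded among the problems on solvable groups in \cite{BaumslagMyasnikovShpilrain02}: does a finitely generated free solvable group of derived length $3$ embed in a finitely presented solvable group? To our knowledge, it has remained open.

We will show that the answer is positive in every derived length. Our proof is an induction, in which the following property of modules is handed from one step to the next.

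\begin{defn}\label{defn:Local}
Let $Q$ be a group, let $A$ be an $\F_2Q$-module and let $N\geq 2$.
\begin{enumerate}
\item A family $\cP$ of finite subspaces of $A$ is $N$-\emph{closed} if it is $Q$-invariant, closed under taking subspaces, and contains the span $\langle Y\rangle$ of a finite set $Y\subseteq A$ as soon as it contains $\langle J\rangle$ for all $J\subseteq Y$ with $|J|\leq N$.
\item The module $A$ is $N$-\emph{local} if it has a finite subspace $V_0$ such that every $N$-closed family containing $V_0$ contains all finite subspaces of $A$.
\end{enumerate}
\end{defn}

This condition becomes stronger as $N$ grows. It says that relations which can be checked on $N$ vectors at a time follow from finitely many of their instances.

\begin{defn}
Let $d\geq 1$. A group $H$ is $d$-\emph{admissible} if for every $N\geq 2$, there exist a solvable group $Q\geq H$ of derived length at most $d$ and an $\F_2Q$-module $A$ such that
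\begin{enumerate}[label=(\Roman*), ref=(\Roman*)]
\item $A\rtimes Q$ is finitely presented,\label{item:FP}
\item $A$ is $N$-local,\label{item:Local}
\item $H$ has infinitely many free orbits on $A$.\label{item:Free}
\end{enumerate}
\end{defn}

The group $Q$ is then finitely presented, being a retract of $A\rtimes Q$. Our main result is the following, where wreath products are restricted.

\begin{thmx}\label{thm:Main}
Let $H$ be a $d$-admissible group and let $r\geq 1$. Then, $\Z^r\wr H$ is $(d+3)$-admissible. In particular, it embeds in a finitely presented solvable group of derived length at most $d+3$.
\end{thmx}

Starting from $H=\Z^r$, we obtain all iterated wreath products of this group (Corollary \ref{cor:Wreath}), and with them the free solvable groups.

\begin{corx}\label{cor:FreeSolvable}
Every finitely generated free solvable group of derived length $n\geq 1$ embeds in a finitely presented solvable group of derived length at most $3n-2$.
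\end{corx}

Consequently, nothing beyond countability and solvability can be said about the sections of finitely presented solvable groups.

\begin{corx}\label{cor:Sections}
For every $n\geq 1$, there is a finitely presented solvable group $G$ such that every countable solvable group of derived length at most $n$ is a quotient of a subgroup of $G$.
\end{corx}

The difficulty is to make all the lamps of $\Z^r\wr H$ commute using finitely many relations. In a permutational wreath product, this requires finitely many orbits on pairs \cite{Cornulier06}. We will instead place the lamps in a group of locally constant functions, that is, in an increasing union of direct powers.

To present these powers, we use diagonals and twisted diagonals, which also appear in Francoeur's construction of intersection-saturated groups \cite{Francoeur23}. He considers the diagonals $\{g_i=g_{i+1}\}$ of a direct power $K^n$, together with one diagonal $\{g_n=f(g_1)\}$ twisted by an automorphism $f$. What is left after imposing all of these conditions is the fixed subgroup of $f$, and he takes this subgroup to be large in order to destroy finite generation. Our argument is similar, but concerns commutators and runs in the opposite direction (Lemma \ref{lemma:Layer}). Once the diagonals and the twisted diagonals are known to be abelian, what is left of the commutator map is invariant under the twists, and we choose twists that have no such invariants.

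The other ingredients come from the metabelian theory. The rings that we use are those of Baumslag and Remeslennikov, and Lemma \ref{lemma:PartialFractions} is a version of their commutation trick. Definition \ref{defn:Local} is modelled on the higher tameness of modules over abelian groups studied by Bieri and Groves \cite{BieriGroves82}.

\section{Proof of Theorem \ref{thm:Main}}

We begin with the groups of functions on which the construction is based.

\begin{notation}
We write $[g,h]=ghg^{-1}h^{-1}$. For an $\F_2$-vector space $V$, we let $V^*=\operatorname{Hom}(V,\F_2)$, with its profinite topology. For $f\in V$, we denote by $e_f\colon V^*\to\Z$ the indicator function of $\{x\mid x(f)=1\}$. The group of locally constant functions from a space $X$ to a group $S$ is denoted by $C(X,S)$.
\end{notation}

If $V$ has a finite basis $Y$, then the monomials $\prod_{y\in J}e_y$, for $J\subseteq Y$, form a basis of the abelian group $C(V^*,\Z)$.

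\begin{notation}
Let $\Omega=\F_2^3$, with basis $t_1,t_2,t_3$, and let $X_V=V^*\times\Omega$. The group $V^3=V\otimes\Omega$ acts on $X_V$ by
\[(f\otimes t)\cdot(x,\omega)=(x,\omega+x(f)t).\]
For a group $S$, we identify $C(X_V,S)$ with $C(V^*,S^\Omega)$, and $S^\Omega$ with the subgroup of constant functions on $V^*$. We set
\[L_V(S)=\langle S^\Omega, V^3\rangle\leq C(X_V,S)\rtimes V^3.\]
\end{notation}

For $W\leq V$, pulling back functions embeds $L_W(S)$ in $L_V(S)$, and $L_V(S)$ is the directed union of the groups $L_W(S)$ with $W$ finite. For a subset $J\subseteq V$, we abbreviate $L_{\langle J\rangle}(S)$ to $L_J(S)$.

\begin{defn}
For a finite space $V$ with basis $Y$, let $\Gamma^N_Y(S)$ be the quotient of the free product $S^\Omega*V^3$ by the normal closure of the kernels of the maps $S^\Omega*\langle J\rangle^3\to L_J(S)$, where $J\subseteq Y$ and $|J|\leq N$. We say that $S$ is $N$-\emph{determined} if the natural map $\Gamma_Y^N(S)\to L_V(S)$ is an isomorphism for all $V$ and $Y$.
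\end{defn}

For $|J|\leq N$, the group $L_J(S)$ embeds in $\Gamma^N_Y(S)$, since it embeds in $L_V(S)$. We will regard it as a subgroup. Note also that an $N$-determined group is $N'$-determined for all $N'\geq N$. Our first examples are abelian $2$-groups.

\begin{lemma}\label{lemma:Top}
An abelian group $\Phi$ of exponent dividing $2^j$ is $(2j+6)$-determined.
\end{lemma}
\begin{proof}
We write $\Phi$ additively, and we let $\Omega$ act on $\Phi^\Omega$ by translation. For $\psi\in C(V^*,\Phi^\Omega)$, we have
\begin{equation}\label{eq:Commutator}
[f\otimes t,\psi]=e_f\,(t-1)\psi.
\end{equation}
Let $c=j+3$. Since $(t_i-1)^2=-2(t_i-1)$, any product of $c$ operators taken among $t_1-1$, $t_2-1$, $t_3-1$ is divisible by $2^j$, and so annihilates $\Phi^\Omega$.

Let $E$ be the normal closure of $\Phi^\Omega$ in $\Gamma=\Gamma^{2c}_Y(\Phi)$. As $\Gamma=E\rtimes V^3$, we must show that $E\to C(V^*,\Phi^\Omega)$ is injective. The group $E$ is generated by the commutators
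\[[y_1\otimes t_{i_1},[y_2\otimes t_{i_2},\dots,[y_l\otimes t_{i_l},\psi]\dots]]\]
with $l\geq 0$, $y_1,\dots,y_l\in Y$ and $\psi\in\Phi^\Omega$. Those with $l=c$ lie in some $L_J(\Phi)$ with $|J|\leq c$, where they are trivial by \eqref{eq:Commutator}. Thus, we only need those with $l<c$. Any two of these lie in a common $L_J(\Phi)$ with $|J|\leq 2c$, where they commute. Hence, $E$ is abelian.

It follows that $E=\sum_{|J|<c}E^J$, where $E^J$ is generated by the commutators with $\{y_1,\dots,y_l\}=J$. Each $E^J$ is contained in $L_J(\Phi)$, so it maps injectively into $(\prod_{y\in J}e_y)\Phi^\Omega$. The sum of these subgroups of $C(V^*,\Phi^\Omega)$ is direct, which proves the lemma.
\end{proof}

The next lemma allows us to add abelian layers one at a time. This is where twisted diagonals come in.

\begin{lemma}\label{lemma:Layer}
Let $N\geq 2$, let $R$ be an $N$-determined group, let $D$ be an abelian normal subgroup of $R$ and let $M$ be a $\Z R$-module. Suppose that there is a subgroup $\Theta\leq D^\Omega$ such that
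\begin{enumerate}
\item $C(V^*,\Theta)\leq L_V(R)$ whenever $\dim V\leq 2$,\label{item:Quadratic}
\item for some $\theta\in\Theta$, the operator $\theta-1$ is bijective on $M^\Omega$,\label{item:NoFixed}
\item every $\Theta$-invariant alternating bi-additive map from $M^\Omega\times M^\Omega$ to an abelian group is zero.\label{item:NoForm}
\end{enumerate}
Then, $L_V(M\rtimes R)=C(X_V,M)\rtimes L_V(R)$ for every $V$, and $M\rtimes R$ is $N$-determined.
\end{lemma}
\begin{proof}
Let $S=M\rtimes R$. We may assume that $V$ is finite, with basis $Y$. If $g\in S^\Omega$, $y\in Y$ and $i\in\F_2$, we denote by $g_{y,i}$ the function on $V^*$ that is equal to $g$ where $x(y)=i$ and is trivial elsewhere. For $J\subseteq Y$, let $B_J$ be the abelian group generated by $\Theta$ and by all $\eta_{y,i}$ with $\eta\in\Theta$ and $y\in J$. By \ref{item:Quadratic}, we have $B_J\leq L_J(R)$.

For $x\in\langle J\rangle^*$ and $m\in M^\Omega$, let $m\delta_x$ be the function with value $m$ at $x$ and $0$ elsewhere. The operator $\prod_{y\in J}(\theta_{y,x(y)}-1)$ sends the constant function $m$ to $((\theta-1)^{|J|}m)\delta_x$. By \ref{item:NoFixed}, the $B_J$-conjugates of $M^\Omega$ therefore generate $C(\langle J\rangle^*,M^\Omega)$. Taking $J=Y$ gives the first assertion.

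We now work in $\Gamma=\Gamma_Y^N(S)$. Since $R$ is $N$-determined, the subgroup of $\Gamma$ generated by $R^\Omega$ and $V^3$ is a copy of $L_V(R)$. For $J\subseteq Y$, let $E_J\leq\Gamma$ be generated by the $B_J$-conjugates of $M^\Omega$. We have just seen that the natural map
\[\pi_J\colon E_J\to C(\langle J\rangle^*,M^\Omega)\]
is surjective. It is bijective when $|J|\leq 2$, because $E_J\leq L_J(S)$ in that case. It is enough to prove that $E_Y$ is normal in $\Gamma$ and that $\pi_Y$ is injective.

\emph{Step 1: $E_Y$ is normal.}
Let $|J|\leq 2$ and $c\in L_J(R)\cap C(X_V,D)$. Then, $c$ commutes with $B_Y$ and conjugates $M^\Omega$ into $E_J\leq E_Y$. The same is true of $c^{-1}$, so $c$ normalises $E_Y$. Now, let $g\in L_J(R)$ with $|J|\leq 1$. As $D$ is normal in $R$, the group $gB_Yg^{-1}$ is generated by elements $c$ of the above kind, so it normalises $E_Y$. Since $gM^\Omega g^{-1}\leq E_Y$, we get $gE_Yg^{-1}\leq E_Y$. These elements $g$ generate $\Gamma$ together with $M^\Omega$, whence the claim.

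We will show that $\pi_J$ is injective by induction on $|J|$. Let us fix $J$ with $|J|>2$ and assume the result for its proper subsets. For $y\in J$, the functions $m_{y,i}$ with $m\in M^\Omega$ form a subgroup $M_{y,i}$ of $E_{\{y\}}$. Let $E_{y,i}$ be generated by the $B_J$-conjugates of $M_{y,i}$. Since $m=m_{y,0}m_{y,1}$, the groups $E_{y,0}$ and $E_{y,1}$ generate $E_J$. It follows that $\pi_J(E_{y,i})$ consists of all functions supported on $\{x\mid x(y)=i\}$.

\emph{Step 2: for every $y\in J$, the groups $E_{y,0}$ and $E_{y,1}$ commute.}
Write $b\in B_J$ as $b_0b_1$, where $b_i$ is supported on $\{x\mid x(y)=i\}$. Then, $b_i$ is a product of elements of the groups $C(\langle y,z\rangle^*,\Theta)$, $z\in J$, all supported on this set. By \ref{item:Quadratic}, each factor lies in $L_{\{y,z\}}(R)$, and it centralises $M_{y,1-i}$, as one sees in $L_{\{y,z\}}(S)$. Thus, $b_i$ lies in $L_V(R)$ and centralises $M_{y,1-i}$. Given $b,b'\in B_J$, the single element $b_0b'_1$ therefore conjugates $M_{y,0}$ as $b$ does, and $M_{y,1}$ as $b'$ does. Since $M_{y,0}$ and $M_{y,1}$ commute, so do these conjugates.

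\emph{Step 3: $E_J$ is nilpotent of class at most $2$.}
From now on, we fix $y\in J$ and put $J'=J\setminus\{y\}$. As $B_{\{y\}}$ normalises $M_{y,i}$, the group $E_{y,i}$ is generated by the elements $u_i=bm_{y,i}b^{-1}$ with $b\in B_{J'}$ and $m\in M^\Omega$. The product $u_0u_1=bmb^{-1}$ lies in $E_{J'}$, which is abelian by induction. For two such products, Step 2 gives
\[1=[u_0u_1,v_0v_1]=[u_0,v_0][u_1,v_1].\]
Hence, $[u_i,v_i]$ belongs to $E_{y,0}\cap E_{y,1}$, which is central in $E_J$.

\emph{Step 4: $\pi_J$ induces an isomorphism $E_J^{\mathrm{ab}}\to C(\langle J\rangle^*,M^\Omega)$.}
In $L_{\{y\}}(S)$, we have $[\theta_{y,i},m]=((\theta-1)m)_{y,i}$. By \ref{item:NoFixed} and the description of the generators of $E_{y,i}$ in Step 3, the homomorphism
\[E_{J'}\times E_{J'}\to E_J^{\mathrm{ab}},\qquad (u,v)\mapsto(\theta_{y,0}-1)u+(\theta_{y,1}-1)v\]
is surjective. Its composition with the map induced by $\pi_J$ is injective, by \ref{item:NoFixed} and the injectivity of $\pi_{J'}$. This proves the claim.

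\emph{Step 5: $E_J$ is abelian.}
By Steps 3 and 4, the commutator of $E_J$ defines an alternating bi-additive map $\beta$ on $C(\langle J\rangle^*,M^\Omega)$. Two distinct points $x,x'\in\langle J\rangle^*$ differ at some element of $J$, so $\beta(m\delta_x,m'\delta_{x'})=0$ by Step 2. It remains to consider the maps $\beta_x(m,m')=\beta(m\delta_x,m'\delta_x)$.

Let $x'$ be the point that agrees with $x$ on $J'$ and differs from it at $y$. The image of the abelian group $E_{J'}$ contains the diagonal $\{m\delta_x+m\delta_{x'}\}$. For $\eta\in\Theta$, the conjugate of $E_{J'}$ by $\eta_{y,x(y)}$ is an abelian subgroup of $E_J$ whose image contains the twisted diagonal $\{(\eta m)\delta_x+m\delta_{x'}\}$. Consequently,
\[\beta_x(m,m')+\beta_{x'}(m,m')=0=\beta_x(\eta m,\eta m')+\beta_{x'}(m,m').\]
Thus, $\beta_x$ is $\Theta$-invariant, and it vanishes by \ref{item:NoForm}. Together with Step 4, this shows that $\pi_J$ is injective.
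\end{proof}

Locality turns these bounded presentations into finite ones. If $A$ is an $\F_2Q$-module, then $Q$ acts on $L_A(S)$, fixing $S^\Omega$ and acting diagonally on $A^3$. If a group $T$ acts on $S$ by automorphisms, then it acts on $L_A(S)$ through the values of functions, fixing $A^3$. The two actions commute.

\begin{lemma}\label{lemma:FinitePresentation}
Let $A$ be an $N$-local $\F_2Q$-module such that $A\rtimes Q$ is finitely presented. Let $T$ be a group acting on an $N$-determined group $S$, and suppose that $L_V(S)\rtimes T$ is finitely presented for every finite $V$. Then, $G=L_A(S)\rtimes(Q\times T)$ is finitely presented.
\end{lemma}
\begin{proof}
For $V\leq A$, let $P_V=(S^\Omega\rtimes T)*V*V*V$, and let $Z_V$ be the kernel of the natural map $P_V\to L_V(S)\rtimes T$. The groups $Q$ and $S^\Omega\rtimes T=L_0(S)\rtimes T$ are finitely presented. So is $P_A\rtimes Q$, since it is the amalgamated product over $Q$ of $(S^\Omega\rtimes T)\times Q$ and three copies of $A\rtimes Q$. This group maps onto $G$, and the kernel is the union of the groups $Z_V$ with $V$ finite.

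Let $V_0$ be as in Definition \ref{defn:Local}. As $P_{V_0}$ is finitely generated and $P_{V_0}/Z_{V_0}$ is finitely presented, $Z_{V_0}$ is the normal closure in $P_{V_0}$ of a finite set. Hence, the quotient $\widetilde G$ of $P_A\rtimes Q$ by the normal closure of $Z_{V_0}$ is finitely presented.

Let $\cP$ be the family of finite subspaces $V\leq A$ such that $Z_V$ has trivial image in $\widetilde G$. It contains $V_0$, is $Q$-invariant and is closed under taking subspaces. Let $Y$ be a finite set such that $\langle J\rangle\in\cP$ for all $J\subseteq Y$ with $|J|\leq N$. Discarding some vectors, we may assume that $Y$ is a basis of $V=\langle Y\rangle$. Since $N\geq 2$, the three copies of $V$ commute in $\widetilde G$ with each other and with $T$. The map $P_V\to\widetilde G$ thus factors through $\Gamma^N_Y(S)\rtimes T=L_V(S)\rtimes T$, so $V\in\cP$. Therefore, $\cP$ is $N$-closed. It must then contain all finite subspaces, which means that $\widetilde G=G$.
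\end{proof}

To verify locality, we will use partial fractions.

\begin{lemma}\label{lemma:PartialFractions}
Let $A$ be an $\F_2Q$-module which is also a vector space over a finite field $F$ of characteristic $2$, the action of $Q$ not being assumed $F$-linear. Let $w$ be an $F$-linear endomorphism of $A$, and let $p_0,\dots,p_N$ be pairwise coprime non-constant polynomials over $F$ such that each $p_i(w)$ is induced by an element of $Q$. For a finite $F$-subspace $W\leq A$, put $W_l=\sum_{i=0}^l w^iW$. If an $N$-closed family $\cP$ contains $W_l$ for some $l\geq\deg(p_0\cdots p_N)-1$, then it contains $W_l$ for all $l$.
\end{lemma}
\begin{proof}
It suffices to show that $W_{l+1}\in\cP$. Let $p=p_0\cdots p_N$. Every polynomial of degree at most $l+1$ can be written as $hp+\sum_i h_i\,p/p_i$ with $\deg h_i<\deg p_i$, and all the terms of this sum have degree at most $l+1$. Hence, $W_{l+1}$ is spanned over $\F_2$ by the vectors $u(w)v$, where $v\in W$ and $u$ is a polynomial of degree at most $l+1$ that is divisible by all but at most one of $p_0,\dots,p_N$. Any $N$ such polynomials have a common factor $p_i$. The corresponding vectors then lie in $p_i(w)W_l$, which belongs to $\cP$.
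\end{proof}

\begin{notation}
Let $g_0=\tau$, $g_1=\tau+1$, $g_2,\dots$ be distinct irreducible polynomials in $\F_2[\tau]$. For $n\geq 1$, we set $\Lambda_n=\F_2[\tau,(g_0\cdots g_n)^{-1}]$. The group of units $\Lambda_n^\times$ is free abelian on $g_0,\dots,g_n$.
\end{notation}

The following fact is standard. We include a proof for completeness.

\begin{lemma}\label{lemma:Metabelian}
Let $M$ be a finitely generated $\Lambda_n$-module and let $U$ be a finitely generated abelian group acting $\Lambda_n$-linearly on $M$. Then, $M\rtimes(U\times\Lambda_n^\times)$ is finitely presented.
\end{lemma}
\begin{proof}
By the theorem of Bieri and Strebel \cite{BieriStrebel80}, it suffices to show that for every homomorphism $\chi\colon U\times\Lambda_n^\times\to\mathbb{R}$, the module $M$ is finitely generated over one of the monoids $\{\chi\geq 0\}$ and $\{\chi\leq 0\}$. Let $O_\chi$ be the subring of $\Lambda_n$ generated by the units $u$ with $\chi(u)\geq 0$. Since $\Lambda_n$ is a finitely generated ring, it is enough to see that it is integral over $O_\chi$ or $O_{-\chi}$.

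If $\Lambda_n$ is not integral over $O_\chi$, then some valuation $v$ of $\F_2(\tau)$ is non-negative on $O_\chi$ but not on $\Lambda_n$. It is one of the valuations at $g_0,\dots,g_n,\infty$, and the restriction of $\chi$ to $\Lambda_n^\times$ is a positive multiple of $v$. As $n\geq 1$, no two of these valuations are negative multiples of each other on $\Lambda_n^\times$. So, this cannot happen for both $\chi$ and $-\chi$.
\end{proof}

We can now describe the groups $S$ and $T$ to which Lemma \ref{lemma:FinitePresentation} will be applied. They depend on two integers $j\geq 2$ and $n\geq 1$. Let $k=2^j$, let $F$ be the field with $2^k$ elements, and let $\Lambda=\bigcup_i\Lambda_n^{1/2^i}$ be the perfect closure of $\Lambda_n$. It contains the units $\tau^z$ for $z\in\Z[1/2]$. We set
\[\Phi=\langle\sigma\rangle\times\langle\iota\rangle\cong\Z/k\times\Z/2,\qquad K=F^\times\times\Z[1/2],\qquad R=K\rtimes\Phi,\]
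where $\sigma(\lambda,z)=(\lambda^2,z)$ and $\iota(\lambda,z)=(\lambda,-z)$. Next, we set
\[M=F\otimes_{\F_2}(\Lambda\oplus\Lambda),\qquad S=M\rtimes R.\]
Here, $\lambda\in F^\times$ and $\sigma$ act on the factor $F$, respectively by multiplication and by squaring. The elements $z\in\Z[1/2]$ and $\iota$ act on the factor $\Lambda\oplus\Lambda$, respectively by $\operatorname{diag}(\tau^z,\tau^{-z})$ and by exchanging the coordinates.

Finally, let $T=\Lambda^\times\rtimes\langle\varphi\rangle$, where $\varphi$ is the Frobenius automorphism of $\Lambda$. This group acts on $M$ through its coordinatewise action on $\Lambda\oplus\Lambda$. We extend this to an action on $S$ by letting $\Lambda^\times$ act trivially on $R$, and by letting $\varphi$ multiply $\Z[1/2]$ by $2$ and fix $F^\times$ and $\Phi$ pointwise.

\begin{lemma}\label{lemma:TheGroupS}
The group $S$ is $(2j+6)$-determined. For every $V$, we have
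\[L_V(R)=C(X_V,K)\rtimes L_V(\Phi)\quad\text{and}\quad L_V(S)=C(X_V,M)\rtimes L_V(R).\]
If $V$ is finite, then $L_V(S)\rtimes T$ is finitely presented.
\end{lemma}
\begin{proof}
By Lemma \ref{lemma:Top}, $\Phi$ is $(2j+6)$-determined. We first apply Lemma \ref{lemma:Layer} to the $\Z\Phi$-module $K$, with $D=\Phi$. In additive notation, we take for $\Theta$ the subgroup generated by the elements $(t-1)(t'-1)\psi$, where $t,t'\in\Omega$ and $\psi\in\Phi^\Omega$. By \eqref{eq:Commutator}, the group $L_V(\Phi)$ contains $\Theta$, $e_f\Theta$ and $e_fe_{f'}\Theta$ for all $f,f'\in V$. This gives condition \ref{item:Quadratic}.

The operator $\sigma\iota-1$ acts as the identity on $F^\times$ and as multiplication by $-2$ on $\Z[1/2]$. It is therefore bijective on $K$, and so is $(\sigma\iota)^{-1}-1$. Let $\psi\in\Phi^\Omega$ take the value $\sigma\iota$ at $0$ and be trivial elsewhere. Every coordinate of $\theta=(t_1-1)(t_2-1)(t_3-1)\psi$ is $(\sigma\iota)^{\pm1}$, so $\theta$ satisfies condition \ref{item:NoFixed}.

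If $\omega\neq\omega'$ in $\Omega$, there are independent $t,t'\in\Omega$ with $\omega'-\omega\notin\langle t,t'\rangle$. Hence, $\Theta$ contains elements with any prescribed coordinate at $\omega$ and trivial coordinate at $\omega'$. Let $\beta$ be an invariant alternating bi-additive map on $K^\Omega$. Prescribing $\sigma\iota$, we see that distinct factors of $K^\Omega$ are orthogonal for $\beta$. Prescribing $\iota$, we see that $F^\times$ and $\Z[1/2]$ are orthogonal within each factor. These two groups are locally cyclic, so $\beta=0$. This is condition \ref{item:NoForm}. Thus, $R$ is $(2j+6)$-determined and $L_V(R)$ is as stated.

We now apply Lemma \ref{lemma:Layer} to the $\Z R$-module $M$, with $D=F^\times$ and $\Theta=D^\Omega$. Condition \ref{item:Quadratic} follows from the description of $L_V(R)$. Let $\zeta$ be a generator of $F^\times$ and let $\theta=(\zeta,\dots,\zeta)$, which satisfies condition \ref{item:NoFixed}. After extending scalars to $F$, the operator $\theta\otimes\theta$ on $M^\Omega\otimes_{\F_2}M^\Omega$ is diagonalisable, with eigenvalues $\zeta^{2^a(1+2^b)}$ for $0\leq a,b<k$. None of these is $1$, because $0<1+2^b<2^k-1$. So $\theta\otimes\theta-1$ is surjective, which gives condition \ref{item:NoForm}.

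It remains to prove the last assertion. If $V$ is finite, then
\[G_1=C(X_V,M\rtimes\Z[1/2])\rtimes T\]
has finite index in $L_V(S)\rtimes T$. Its subgroup
\[G_0=C\bigl(X_V,F\otimes(\Lambda_n\oplus\Lambda_n)\bigr)\rtimes\bigl(C(X_V,\Z)\times\Lambda_n^\times\bigr)\]
is finitely presented by Lemma \ref{lemma:Metabelian}. We have $\varphi G_0\varphi^{-1}\leq G_0$, and $\bigcup_{i\geq 0}\varphi^{-i}G_0\varphi^i$ is the kernel of the projection $G_1\to\langle\varphi\rangle\cong\Z$. Thus, $G_1$ is an ascending HNN extension of $G_0$, and it is finitely presented.
\end{proof}

All the pieces of the proof of the main theorem are now in place.

\begin{MainThm}
Let $H$ be a $d$-admissible group and let $r\geq 1$. Then, $\Z^r\wr H$ is $(d+3)$-admissible. In particular, it embeds in a finitely presented solvable group of derived length at most $d+3$.
\end{MainThm}
\begin{proof}
Let $N\geq 2$ and $s=N^2+1$. We form the above groups with $n=N$ and with $j$ so large that $k=2^j>s$. By assumption, there exist a solvable group $Q\geq H$ of derived length at most $d$ and a $\max(s,2j+6)$-local $\F_2Q$-module $A$ satisfying \ref{item:FP} and \ref{item:Free}. We define
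\[Q'=L_A(R)\rtimes(Q\times T),\qquad A'=C(X_A,M).\]
The subgroup $C(X_A,K)\times\Lambda^\times$ of $Q'$ is abelian and normal, with quotient $(L_A(\Phi)\rtimes Q)\times\langle\varphi\rangle$. As $L_A(\Phi)$ is metabelian, $Q'$ is solvable of derived length at most $d+3$. By Lemmas \ref{lemma:TheGroupS} and \ref{lemma:FinitePresentation}, the group
\[A'\rtimes Q'=L_A(S)\rtimes(Q\times T)\]
is finitely presented, so condition \ref{item:FP} holds for $A'$ and $Q'$.

Let us show that $A'$ is $N$-local. Let $\F_2[\tau]_l$ denote the space of polynomials of degree at most $l$. For a finite subspace $V\leq A$, put
\[A'_l(V)=C\bigl(X_V,F\otimes(\F_2[\tau]_l\oplus\F_2[\tau]_l)\bigr)\leq A'.\]
Let $l_0=\deg(g_0\cdots g_N)$, let $V_0\leq A$ witness that $A$ is $s$-local, and let $\cP'$ be an $N$-closed family of subspaces of $A'$ containing $A'_{l_0}(V_0)$. The family
\[\cP=\{V\leq A \text{ finite}\mid A'_{l_0}(V)\in\cP'\}\]
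contains $V_0$, is $Q$-invariant and is closed under taking subspaces. We claim that it is $s$-closed. By induction, it is enough to show that $\langle Y\rangle\in\cP$ whenever $Y$ is a finite linearly independent set with $|Y|>s$, all of whose proper subsets span members of $\cP$.

Choose distinct $y_1,\dots,y_s\in Y$, and let $W=A'_{l_0}(\langle Y\setminus\{y_1,\dots,y_s\}\rangle)$. Choose also $\lambda_1,\dots,\lambda_s\in F$ linearly independent over $\F_2$, and consider the function
\[w=\lambda_1e_{y_1}+\dots+\lambda_se_{y_s}\colon X_A\to F,\]
which acts on $A'$ by multiplication. The space $W_N=\sum_{i=0}^Nw^iW$ is contained in the span of the vectors $(\prod_{i\in I}e_{y_i})v$, where $v\in W$ and $|I|\leq N$. Since $s>N^2$, any $N$ of these vectors lie in $A'_{l_0}(\langle Y\setminus\{y_i\}\rangle)$ for some $i$. Therefore, $W_N\in\cP'$.

The function $w$ takes $2^s$ values, and $|F|\geq 2^{s+1}$. We can thus find distinct elements $c_0,\dots,c_N\in F$ outside of its image. The functions $w-c_i$ belong to $C(X_A,F^\times)\leq Q'$, so $W_l\in\cP'$ for all $l$ by Lemma \ref{lemma:PartialFractions}. As $w$ separates the points of $\langle y_1,\dots,y_s\rangle^*$, we have $W_l=A'_{l_0}(\langle Y\rangle)$ for large $l$. This proves the claim.

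It follows that $A'_{l_0}(V)\in\cP'$ for every finite $V$. We apply Lemma \ref{lemma:PartialFractions} once more, this time over $\F_2$, to the multiplication by $\tau$ and the polynomials $g_0,\dots,g_N$. We obtain that $A'_l(V)\in\cP'$ for all $l$ and $V$. Every finite subspace of $A'$ is mapped into some $A'_l(V)$ by an element of $T$: one applies a power of $\varphi$ and clears denominators. Hence, $\cP'$ contains all finite subspaces of $A'$, and condition \ref{item:Local} holds.

Finally, let us find the wreath product in $Q'$. For $f\in A$, let $\chi_f=(-1)^{e_f}$, seen as an element of $C(X_A,\Z[1/2])\leq Q'$. These functions are distinct characters of $A^*$, so they are linearly independent, and we have $h\chi_fh^{-1}=\chi_{hf}$ for $h\in H$. Choose $f_1,\dots,f_r\in A$ in distinct free $H$-orbits. Then, $\chi_{f_1},\dots,\chi_{f_r}$ and $H$ generate a subgroup $H'\leq Q'$ isomorphic to $\Z^r\wr H$.

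Let $\zeta$ be a generator of $F^\times$. For $i\in\Z$, consider the function $v_i=\zeta^{e_{f_1}}\otimes(g_1^i,0)\in A'$. An element of $H'$ has the form $zh$ with $z\in C(X_A,\Z)$ and $h\in H$, and
\[zh\cdot v_i=\zeta^{e_{hf_1}}\otimes(\tau^zg_1^i,0).\]
Over $\F_2$, two non-zero pure tensors are equal only if their factors are. Thus, $zh\cdot v_i=v_{i'}$ forces $hf_1=f_1$, $z=0$ and $i=i'$, and then $h=1$. The vectors $v_i$ therefore lie in distinct free $H'$-orbits, which is condition \ref{item:Free}.
\end{proof}

\section{New subgroups of finitely presented solvable groups}

In order to use Theorem \ref{thm:Main}, we need a first admissible group. It is provided by the metabelian groups of Baumslag and Remeslennikov.

\begin{lemma}\label{lemma:Base}
For every $r\geq 1$, the group $\Z^r$ is $1$-admissible.
\end{lemma}
\begin{proof}
Given $N\geq 2$, let $n=\max(N,r)$, $A=\Lambda_n$ and $Q=\Lambda_n^\times$. The group $A\rtimes Q$ is finitely presented by Lemma \ref{lemma:Metabelian}. By Lemma \ref{lemma:PartialFractions}, an $N$-closed family containing the space of polynomials of degree at most $\deg(g_0\cdots g_N)$ contains every finite subspace of $\F_2[\tau]$. Clearing denominators, we see that it contains every finite subspace of $A$. Thus, $A$ is $N$-local. Lastly, the powers of $\tau$ lie in distinct free orbits of $\langle g_1,\dots,g_r\rangle\cong\Z^r$.
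\end{proof}

Induction on $n$ immediately gives the following.

\begin{cor}\label{cor:Wreath}
Let $r\geq 1$, and define $H_1=\Z^r$ and $H_{n+1}=\Z^r\wr H_n$. Then, $H_n$ is $(3n-2)$-admissible. In particular, it embeds in a finitely presented solvable group of derived length at most $3n-2$.
\end{cor}

From this, we deduce the answer to the question of Baumslag and Remeslennikov.

\begin{corFree}
Every finitely generated free solvable group of derived length $n\geq 1$ embeds in a finitely presented solvable group of derived length at most $3n-2$.
\end{corFree}
\begin{proof}
Let $F_r$ be the free group of rank $r$. By a theorem of Magnus \cite{Magnus39}, if $U$ is a normal subgroup of $F_r$, then $F_r/[U,U]$ embeds in $\Z^r\wr(F_r/U)$. By induction, $F_r/F_r^{(n)}$ embeds in the group $H_n$ of Corollary \ref{cor:Wreath}.
\end{proof}

\begin{corSections}
For every $n\geq 1$, there is a finitely presented solvable group $G$ such that every countable solvable group of derived length at most $n$ is a quotient of a subgroup of $G$.
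\end{corSections}
\begin{proof}
The derived subgroup of $F_2$ is free of countably infinite rank. Hence, every countable solvable group of derived length at most $n$ is a quotient of $F_2'/F_2^{(n+1)}$. It suffices to apply Corollary \ref{cor:FreeSolvable} to $F_2/F_2^{(n+1)}$.
\end{proof}

We have no reason to think that the bound $3n-2$ is optimal, and for $n=2$ it is not.

\begin{qu}
Does every finitely generated free solvable group of derived length $n$ embed in a finitely presented solvable group of derived length $n$?
\end{qu}

Our argument also does not allow us to replace sections by subgroups in Corollary \ref{cor:Sections}, even for recursively presented groups. The full solvable analogue of Higman's theorem is therefore not settled here.

\begin{qu}
Does every finitely generated recursively presented solvable group embed in a finitely presented solvable group?
\end{qu}

We end by returning to the problem for which twisted diagonals were used in \cite{Francoeur23}. A group is \emph{intersection-saturated} if, for every $n$, one can find $n$ subgroups for which it is prescribed arbitrarily which of the $2^n-1$ intersections are finitely generated. Francoeur obtained finitely presented amenable examples from the Grigorchuk group. The groups constructed above give solvable ones.

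\begin{cor}
There exist finitely presented solvable intersection-saturated groups.
\end{cor}
\begin{proof}
By \cite[Theorem A]{Francoeur23}, a group is intersection-saturated if it contains all finite direct powers of a finitely generated group that has an automorphism whose fixed subgroup is not finitely generated. The group $\Z/2\wr\Z$ has such an automorphism, namely conjugation by a non-trivial element of its base group, and it embeds in the subgroup $M\rtimes\Z[1/2]$ of $S$. The finitely presented solvable group $A'\rtimes Q'$ obtained in the proof of Theorem \ref{thm:Main} for $H=\Z$ contains $C(X_A,M\rtimes\Z[1/2])$. As $X_A$ is an infinite profinite space, it contains $(\Z/2\wr\Z)^n$ for all $n$.
\end{proof}

\end{document}
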